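\documentclass[11pt]{article}
\usepackage{amsthm, amsmath, amssymb, amsfonts, enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}

\title{Recognising common graphs is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
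\maketitle

\begin{abstract}
Call a graph $H$ \emph{common} if, among all red--blue colourings of the edges of a large complete graph, the random one has asymptotically the fewest monochromatic copies of $H$.
We prove that no algorithm decides whether a given graph is common, even if every block of the graph is an edge or a $5$-cycle. The long-standing problem of classifying common graphs therefore has no effective solution.
\end{abstract}

\section{Introduction}

Every red--blue colouring of the edges of a large complete graph contains many monochromatic copies of a fixed graph $H$, and the least possible number is called the \emph{Ramsey multiplicity} of $H$. The graph $H$ is \emph{common} if this minimum is asymptotically attained by tossing a fair coin for each edge. The first interesting example is the triangle, by a theorem of Goodman~\cite{G59}.

Erd\H{o}s~\cite{E62} expected the same behaviour of all complete graphs, and Burr and Rosta~\cite{BR80} of all graphs. However, Sidorenko~\cite{S89} showed that a triangle with a pendant edge is uncommon, and Thomason~\cite{T89} that $K_4$ is uncommon. Jagger, \v{S}\v{t}ov\'{\i}\v{c}ek, and Thomason~\cite{JST96} extended the latter result to every graph containing $K_4$. Meanwhile, the known common graphs have become more and more varied. They include the $5$-wheel~\cite{HHKNR12}, many tripartite graphs~\cite{GLLV22}, the graphs of arbitrary chromatic number found by Kr\'al', Volec, and Wei~\cite{KVW25}, and the highly connected versions of these due to Ko and Lee~\cite{KL23}.

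The main problem behind all this work is to characterise the common graphs; see, e.g., \cite{GLLV22,KL23,KVW25,LN26}. As noted in~\cite{KVW25}, not even a conjectural answer has been proposed. We show that no answer can be an effective criterion.

\begin{theorem}\label{main}
It is undecidable whether a given graph is common. More precisely, there is an algorithm that turns each polynomial $p$ with integer coefficients into a graph $H_p$, all of whose blocks are edges or $5$-cycles, such that $H_p$ is common if and only if $p$ has no integer root.
\end{theorem}

The first sentence follows from the second by the Davis--Putnam--Robinson--Matiyasevich theorem~\cite{M93}, which states that the set of integer polynomials with an integer root is $\Sigma_1$-complete. The graphs $H_p$ are outerplanar and have no even cycles. They are not connected.

A finite colouring, with loops also coloured, is a \emph{witness} for $H$ if its balanced blow-ups have asymptotically fewer monochromatic copies of $H$ than the random colouring. A graph is uncommon exactly when it has a witness, since such colourings are dense among graph limits~\cite{L12}. As one can search for witnesses, and for proofs, Theorem~\ref{main} has the following immediate consequences.

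\begin{corollary}
Recognising common graphs is $\Pi_1$-complete. No computable function of $|V(H)|$ bounds the size of the smallest witness for an uncommon graph $H$. For every consistent, effectively axiomatised extension of Peano arithmetic, there is a common graph for which the theory does not prove that no witness exists.
\end{corollary}

In particular, no system of finite, mechanically checkable certificates, such as those of the flag algebra method, captures all common graphs.

The closest earlier result is the theorem of Hatami and Norine~\cite{HN11} that linear inequalities between homomorphism densities are undecidable. Like the work of Ioannidis and Ramakrishnan~\cite{IR95} before it, it starts from Hilbert's tenth problem, and so do we. For related results on weighted graphs and on hypergraph Tur\'an densities, see~\cite{BRW24} and~\cite{LL26}. The reduction in~\cite{HN11} stores the polynomial in the signed coefficients of a combination of many graphs. Commonality offers only one graph, no coefficients, and a prescribed threshold, so a different encoding is needed.

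We first find a common graph for which the random colouring is a very degenerate minimiser: along a large family of perturbations of size $\nu$, the count increases only by order $\nu^6$. We then add components whose contribution is a prescribed expression of order $\nu^4$. Whether this expression can be negative depends on whether a counter machine built from $p$ has a periodic run.
Several ingredients come from earlier work. The tension between odd cycles and pendant edges goes back to~\cite{JST96,S89}, and Lee and Noel~\cite{LN26} studied how far extra triangles can offset extra edges. Tree-like gluings of odd cycles are treated in~\cite{BMN24,GLLV22}. Using one large part of the graph to dispose of the colourings far from the optimal ones is an idea of~\cite{KVW25}.

\section{Proof of the main theorem}

We use graph limits~\cite{L12}. A graphon is a symmetric measurable function $W:\Omega^2\to[0,1]$ on a probability space, and $t(H,W)=\E\prod_{vw\in E(H)}W(y_v,y_w)$ for independent points $y_v\in\Omega$. We identify kernels with integral operators, so that powers of kernels are operator powers. We write $\|\cdot\|$ for the $L^2$-norm and $(f\otimes g)(y,y')=f(y)g(y')$.

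Put $U=2W-1$. For a colour $\kappa\in\{+1,-1\}$, let $W_\kappa=1+\kappa U$ and $\tau_\kappa(F)=t(F,W_\kappa)$. Then $H$ is common if and only if $\tau_+(H)+\tau_-(H)\ge2$ for every $W$. Set
\[
u=U1,\qquad \eps=\E u,\qquad x=\E u^2,\qquad \zeta=Uu-x,
\]
and note that $\E\zeta=0$. For each colour, set
\begin{gather*}
d=1+\kappa u,\qquad h(y)=W_\kappa^5(y,y),\\
T_1(y,y')=W_\kappa(y,y')W_\kappa^4(y,y'),\qquad T_2(y,y')=W_\kappa^2(y,y')W_\kappa^3(y,y').
\end{gather*}
We attach the index $\kappa$ to these only when both colours are in play. The kernel $T_i$ counts $5$-cycles on which $y$ and $y'$ are at distance $i$. We have $T_i1=h$, $0\le T_i,h\le32$, and $h\le8d^2$. If $\E h>0$, let $\pi$ be the probability measure with density $h/\E h$.

Let $S=(h_++h_-)/2$. Summing over the even edge sets of a rooted $5$-cycle gives
\[
S=1+u^2+2Uu+2x+4\eps u+\eps^2+2U^3u+2u\,U^2u+(Uu)^2.
\]
Substitute $Uu=x+\zeta$ and write $S_0(x)=1+5x+5x^2$. Then
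\begin{equation}\label{S}
S=S_0(x)+(1+2x)(u^2-x)+O(|\zeta|+\|\zeta\|+|\eps|),\qquad \E S=S_0(x)+5\eps^2+5\|\zeta\|^2.
\end{equation}

We weight the two colours by $\omega_\kappa=\E h_\kappa/(2\E S)$ and define
\[
L(F)=\sum_\kappa\omega_\kappa\log\tau_\kappa(F),\qquad D=\sum_\kappa\omega_\kappa\log(2\omega_\kappa)\ge\tfrac12(\omega_+-\omega_-)^2,
\]
omitting any term with $\omega_\kappa=0$. The functional $L$ is additive over components, and we extend it linearly to formal rational combinations of connected graphs. By concavity of the logarithm,
\begin{equation}\label{gibbs}
\log\frac{\tau_+(H)+\tau_-(H)}2\ge L(H)-D.
\end{equation}

For every connected graph $F$ used below, $L(F)$ is bounded independently of $W$. The upper bound is trivial. For the lower bound, note that $\E_\pi\log h\ge\log\E h$ and $\E_\pi\log d\ge\frac12\log(\E h/8)$. Apart from one star, each of our graphs has the property that $\tau(F)/\E h$ is the expectation of a product of factors $h(Y)$ and $d(Y)$, where every $Y$ has law $\pi$. Jensen's inequality then gives $\log\tau(F)\ge-O(1+|\log\E h|)$. For a star with $\ell\ge2$ edges, the same follows from $\E d^\ell\ge(\E h/8)^{\ell/2}$. Finally, $\omega_\kappa\log\E h_\kappa$ is bounded.

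\paragraph{A degenerate minimum.}
Let $c$ be a large integer, to be fixed in Proposition~\ref{base}. Write
\[
A_n(t)=\frac{(1+t)^n+(1-t)^n}2,\qquad \Delta(t)=\frac{(1-t)^c-(1+t)^c}{(1-t)^c+(1+t)^c},
\]
so that $(1+\Delta(t))(1+t)^c=1/A_{-c}(t)$. Define a function $\rho$, the same for both colours, by
\[
h_\kappa=S\,(1+\Delta(\kappa u))+\kappa\rho,
\]
and put
\[
\delta^2=\eps^2+D+\|\zeta\|^2+\|u^2-x\|^2+\|\rho\|^2,\qquad \nu=(\delta^2+x^3)^{1/6}.
\]
If $\delta=0$, then $|u|$ and $hd^c$ are constant. In other words, $c$ pendant edges at a vertex then exactly cancel the effect of one pendant $5$-cycle. In general $\nu$ is bounded, $\delta\le\nu^3$, $x\le\nu^2$, and $\E u^6=O(\nu^6)$.

Implied constants, and the threshold in the phrase `$\nu$ is small', may depend on $c$ and on the graphs and polynomials under discussion, but never on $W$. They come from Taylor's theorem, H\"older's inequality, and linear algebra applied to explicit data, so they can be computed. The constants in Proposition~\ref{base} are absolute and can be built into the algorithm.

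Call a pair of quantities $X_+,X_-$ \emph{tame} if there are computable rationals $\gamma_0,\dots,\gamma_3$ such that, for small $\nu$,
\[
X_\kappa=\gamma_0+\gamma_1x+\gamma_2x^2+\gamma_3\E(u\rho)+\kappa Y+O(\nu^6),
\]
where $Y=O(\delta)$ does not depend on $\kappa$. Since $\E(u\rho)=O(\nu^4)$, sums and products of tame pairs are tame, and so are reciprocals and logarithms of tame pairs with $\gamma_0=1$. As $\omega_+-\omega_-=O(\delta)$, averaging removes $Y$:
\begin{equation}\label{average}
\sum_\kappa\omega_\kappa X_\kappa=\gamma_0+\gamma_1x+\gamma_2x^2+\gamma_3\E(u\rho)+O(\nu^6).
\end{equation}

The \emph{flower} $F_{n,\ell}$ consists of $n$ five-cycles and $\ell$ pendant edges sharing one vertex. Thus $\tau(F_{n,\ell})=\E(h^nd^\ell)$, $F_{1,0}=C_5$, and $F_{0,\ell}=K_{1,\ell}$.

\begin{lemma}\label{flower}
The pairs $\tau_\kappa(F_{n,\ell})$ and $\log\tau_\kappa(F_{n,\ell})$ are tame with $\gamma_3=n(\ell-c(n-1))$. Their coefficients $\gamma_0,\gamma_1,\gamma_2$ are the first Taylor coefficients of $\Phi_{n,\ell}$ and $\log\Phi_{n,\ell}$, respectively, where
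\[
\Phi_{n,\ell}(x)=\tfrac12S_0(x)^n\sum_{t=\pm\sqrt x}(1+\Delta(t))^n(1+t)^\ell.
\]
\end{lemma}

\begin{proof}
Let $\sigma=S-S_0(x)$. By~\eqref{S}, $\|\sigma\|=O(\delta)$ and $\E\sigma=O(\delta^2)$. Expanding in $\sigma$ and $\rho$,
\[
h^nd^\ell=f_0(\kappa u)+\sigma f_1(\kappa u)+\kappa\rho f_2(\kappa u)+O(\sigma^2+\rho^2),
\]
where the $f_i$ are rational functions without poles in $[-1,1]$, with
\[
f_0(t)=S_0(x)^n(1+\Delta(t))^n(1+t)^\ell,\qquad f_2(t)=nS_0(x)^{n-1}(1+\Delta(t))^{n-1}(1+t)^\ell.
\]
Write $f_i(t)=f_i^{\rm e}(t^2)+tf_i^{\rm o}(t^2)$ and expand around $u^2=x$. The part of the expectation that is even in $\kappa$ is
\[
\E\big[f_0^{\rm e}(u^2)+\sigma f_1^{\rm e}(u^2)+u\rho f_2^{\rm o}(u^2)\big]=\Phi_{n,\ell}(x)+f_2^{\rm o}(x)\E(u\rho)+O(\delta^2).
\]
The odd part is $\kappa$ times $\eps f_0^{\rm o}(x)+O(\delta)=O(\delta)$. As $\Delta(t)=-ct+O(t^3)$, we have $f_2^{\rm o}(x)=n(\ell-c(n-1))+O(x)$. Finally, $\Phi_{n,\ell}(0)=1$, so we may take logarithms.
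\end{proof}

The next proposition provides the degenerate minimum. Its proof is independent of the encoding, and we defer it to the end of the section.

\begin{proposition}\label{base}
For every sufficiently large integer $c$, there are positive rationals $m,m',c_0$ such that $B=m\cdot C_5+F_{2,c}+m'\cdot K_{1,2c}$ satisfies
\[
c_0\nu^6\le L(B)=O(\nu^6)
\]
for every graphon. Moreover, the vectors $(\gamma_1,\gamma_2)$ of $\log\tau_\kappa(C_5)$ and of $\log\tau_\kappa(K_{1,2c})$ are linearly independent.
\end{proposition}

Fix such a $c$. By adding many copies of $B$, we can now absorb any error of order $\nu^6$.

\paragraph{Prescribing the terms of order four.}
In this part, $\nu$ is small, a colour is fixed, and norms and inner products are taken with respect to $\pi$. As $\E h$ is close to $1$, the density of $\pi$ is at most $64$. The operators $Q_if=(T_if)/h$, $i=1,2$, are self-adjoint Markov operators on $L^2(\pi)$. For $j\in\{0,\pm1\}$, let
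\[
w_j=h^3d^{3c+j},\qquad a_j=\frac{w_j}{\E_\pi w_j}-1,\qquad a=\frac{a_1-a_{-1}}2,\qquad b_j=a_j-ja.
\]
These functions are bounded, $a$ and the $b_j$ have $\pi$-mean zero, and $b_1=b_{-1}$.

\begin{lemma}\label{labels}
We have $\|a\|_6=O(\nu)$, $\|a-\kappa u\|=O(\nu^2)$, $\|a^2-x\|=O(\nu^3)$, and $\|b_j\|=O(\nu^3)$. Moreover, $\|a\|^2$ is tame with $\gamma_0=0$.
\end{lemma}

\begin{proof}
The function $1/A_{-c}(t)$ is a smooth function of $t^2$ on $[-1,1]$, and it stays so after division by $1-t^2$. As $(1+t)^{-1}=(1-t)/(1-t^2)$, there are numbers $C_j=1+O(x)$ with
\[
w_j=C_j(1+j\kappa u)+O\big(|u^2-x|+|S-S_0(x)|+|\rho|\big).
\]
The error has norm $O(\nu^3)$. Since $h-1$ has $L^2$-norm $O(\nu)$ in the original measure, $\bar u=\E_\pi(\kappa u)$ is $O(\nu^2)$. Hence $a_j$ differs from $j(\kappa u-\bar u)$ by a bounded function of norm $O(\nu^3)$, which gives the four estimates. Finally, $\|a\|^2$ is a rational expression in densities of flowers, so Lemma~\ref{flower} applies.
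\end{proof}

A \emph{frame} consists of a finite-dimensional rational inner product space $\cV$, a unit vector $e_0$, and self-adjoint operators $X_1,X_2$ with the following property: every operator on $\cV$ equals $P(X)=P(X_1,X_2)$ for some noncommutative rational polynomial $P$ without constant term. Given a frame, fix a linear map $z\mapsto P_z$ from $\cV$ to such polynomials with $P_z(X)e_0=z$. Let $\cR$ consist of $P_{e_0}-1$ and the polynomials $\mathsf x_iP_z-P_{X_iz}$, where $\mathsf x_1,\mathsf x_2$ are the indeterminates and $z$ runs through a basis of $\cV$. Define
\[
\iota_\kappa^2=\sum_{P\in\cR}\|P(Q)a\|^2,\qquad\text{where }P(Q)=P(Q_1,Q_2).
\]
This measures how far $(a,Q_1,Q_2)$ is from a scaled copy of $(e_0,X_1,X_2)$. Induction on the length of a word $w$ shows that $\|w(Q)a-P_{w(X)e_0}(Q)a\|=O(\iota)$. Hence $\|P(Q)a\|=O(\iota)$ for each polynomial $P$ with $P(X)e_0=0$. Choose $P$ with $P(X)$ the orthogonal projection onto $e_0$, and let $P^*$ be $P$ with its words reversed. Applying the last estimate to $P-1$ and to $P^*w-\langle e_0,w(X)e_0\rangle$ gives
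\begin{equation}\label{pinned}
\langle a,w(Q)a\rangle=\langle a,P^*(Q)w(Q)a\rangle+O(\iota\|a\|)=\langle e_0,w(X)e_0\rangle\|a\|^2+O(\iota\|a\|).
\end{equation}

A \emph{test} $\cT$ is a rational linear combination of expressions
\[
1,\qquad \langle z,z'\rangle,\qquad \langle zz',Q^k(z''z''')\rangle\quad(k=0,1,2)
\]
in finitely many function variables and one operator $Q$. Suppose that each variable is identified with a vector of $\cV$. We write $\cT_\kappa$ for $\|a\|^4$ times the value of $\cT$ at $Q=Q_1$ and $z=P_z(Q_1,Q_2)a/\|a\|$. This is a homogeneous expression of degree four in $a$, and it is zero if $a=0$.

\begin{proposition}\label{gadgets}
Given a frame and a test, one can compute a rational combination $G$ of connected graphs whose blocks are edges or $5$-cycles such that, for small $\nu$,
\[
L(G)=\sum_\kappa\omega_\kappa\big(\iota_\kappa^2+\cT_\kappa+O(\iota_\kappa\nu^3)\big)+O(\nu^6).
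\]
All coefficients of $G$ are nonnegative, except possibly those of $C_5$ and $K_{1,2c}$.
\end{proposition}

\begin{proof}
Let $T$ be a tree of maximum degree at most four with edges labelled $1$ or $2$, and let $j:V(T)\to\{0,\pm1\}$. Replace each edge labelled $i$ by a $5$-cycle on which its ends are at distance $i$. At each $v\in V(T)$, add pendant $5$-cycles until $v$ lies in exactly four cycles, and then add $3c+j_v$ pendant edges. Call the result $F(T,j)$.

Let $(Y_v)_{v\in V(T)}$ be the stationary Markov chain indexed by $T$ that moves by $Q_i$ along edges labelled $i$. Then $\tau(F(T,j))=\E h\cdot\E\prod_vw_{j_v}(Y_v)$. Since $\tau(F_{4,3c+j})=\E h\cdot\E_\pi w_j$, Lemma~\ref{flower} shows that $\log\tau(F(T,j))$ is the sum of a tame quantity with $\gamma_0=0$ and
\[
\Lambda(T,j)=\log\E\prod_v\big(1+j_va(Y_v)+b_{j_v}(Y_v)\big).
\]

For $A\subseteq V(T)$, put $t_A=\E\prod_{v\in A}a(Y_v)$ and $j_A=\prod_{v\in A}j_v$. Expand the product in $\Lambda(T,j)$. Terms with a single factor have mean zero. By Lemma~\ref{labels} and H\"older's inequality, a term with $k$ factors $a$ and $l$ factors $b$ is $O(\nu^{\min(k+3l,6)})$. If $j$ is nonzero at no more than four vertices, it follows that
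\begin{equation}\label{expansion}
\Lambda(T,j)=M_2+M_3+M_4+M'-\tfrac12M_2^2-M_2M_3+O(\nu^6).
\end{equation}
Here $M_k=\sum_{|A|=k}j_At_A$, and $M'$ is the sum of the terms with one factor $b$ and one or two factors $a$.

We average~\eqref{expansion} over all $j$ with a given support $A$ and a given sign $j_A=\pm1$, where $|A|\in\{2,4\}$. Recall that $b_{j_v}$ does not depend on the sign of $j_v$. If $|A|=4$, then $j_{A'}$ averages to zero for every nonempty proper subset $A'\subset A$, and $M_2M_3$ is odd in $j$. So the average is
\begin{equation}\label{four}
\pm t_A+(\text{a rational quadratic form in the $t_{A'}$ with }|A'|=2)+O(\nu^6).
\end{equation}
If $T$ is a path with ends $A=\{v,v'\}$ whose labels spell a nonempty word $w$, then $t_A$ equals $t_w:=\langle a,w(Q)a\rangle$, and the average is
\begin{equation}\label{two}
\pm(t_w+t'_w)-\tfrac12t_w^2+O(\nu^6),\qquad t'_w=\sum_{v''\notin A}\E\big[a(Y_v)\,b_0(Y_{v''})\,a(Y_{v'})\big].
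\end{equation}

As the $P_z$ have no constant term, each $\langle zz',Q^k(z''z''')\rangle$ contributes to $\cT_\kappa$ a combination of quantities $t_A$, with $A$ the set of four leaves of a tree as above. We produce all of these, with the required signs, by~\eqref{four}.

Next write $\iota^2=c_\emptyset\|a\|^2+\sum_{w\neq\emptyset}c_wt_w$ and use~\eqref{two} to produce $\sum_{w\ne\emptyset}c_w(t_w+t'_w)$. To control the terms $t'_w$, replace $Q_i$ by $(1+sb_0/2)Q_i(1+sb_0/2)$ and $a$ by $(1-sb_0/2)a$, and differentiate at $s=0$. The derivative of $t_w$ is $t'_w$. The derivative of $\|a\|^2$ is $-\langle b_0,a^2-x\rangle=O(\nu^6)$. The derivative of each $P(Q)a$ has norm $O(\|b_0\|)=O(\nu^3)$, so the derivative of $\iota^2$ is $O(\iota\nu^3)$. Therefore $\sum_{w\neq\emptyset}c_wt'_w=O(\iota\nu^3+\nu^6)$.

The remaining terms of~\eqref{four}, \eqref{two}, and $\cT_\kappa$ are products of two quantities $t_w$, with the empty word allowed. By~\eqref{pinned}, each is a rational multiple of $\|a\|^4$ up to $O(\iota\nu^3)$. We have thus built a combination $\sum_Fm_FF$ with $m_F\ge0$ and
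\[
\sum_Fm_F\log\tau_\kappa(F)=\iota_\kappa^2+\cT_\kappa+Z_\kappa+O(\iota_\kappa\nu^3+\nu^6),
\]
where $Z_\kappa$ is tame with $\gamma_0=0$. The flowers $F_{4,3c\pm1}$ have $\gamma_3=\pm4$, so a nonnegative multiple of one of them cancels $\gamma_3$. The graphs $C_5$ and $K_{1,2c}$ have $\gamma_3=0$, and by Proposition~\ref{base} a rational combination of them cancels $\gamma_1$ and $\gamma_2$. Now apply~\eqref{average}.
\end{proof}

\paragraph{A test for Diophantine equations.}
Let $p$ have $k$ unknowns and degree $q$. We may assume $q\ge1$. After replacing each unknown by a difference of two, we may also assume that $p$ has a root in nonnegative integers whenever it has an integer root.

A \emph{state} is a vector $\xi=(\lambda,\xi_1,\dots,\xi_k)\in\mathbb R^{k+1}$. Let $\tilde p(\xi)=\lambda^qp(\xi_1/\lambda,\dots,\xi_k/\lambda)$, a polynomial in $\xi$. A \emph{move} keeps $\lambda$ fixed. It either adds $\lambda$ to one counter $\xi_i$ or, provided that $\tilde p(\xi)=0$, resets all counters to zero. The moves from $\xi$ to $\xi'$ are the zeros of $R=R_0R_1\cdots R_k$, where
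\begin{align*}
R_0(\xi,\xi')&=(\lambda'-\lambda)^2+\sum_j(\xi'_j)^2+\tilde p(\xi)^2,\\
R_i(\xi,\xi')&=(\lambda'-\lambda)^2+\sum_j(\xi'_j-\xi_j-\lambda\one_{j=i})^2\qquad(1\le i\le k).
\end{align*}
A nonnegative root $(n_1,\dots,n_k)$ of $p$ gives a cyclic sequence of moves in $[0,1]^{k+1}$ with $\lambda=1/(1+\sum n_i)$: count up to $\lambda(n_1,\dots,n_k)$ and reset. If there is no root, a potential function rules out even approximate cycles. Put
\[
N_1=2q+2,\qquad N_2=(2k+2)(N_1+2),\qquad N=N_1+N_2.
\]

\begin{lemma}\label{potential}
From $p$ and $C_0\ge1$ one can compute $C$ with the following property. If $p$ has no integer root, then there is a Borel function $\psi:[-C_0,C_0]^{k+1}\to[-C,C]$ such that
\[
\psi(\xi')-\psi(\xi)\ge\lambda^N-C\,R(\xi,\xi')\qquad\text{for all }\xi,\xi'\in[-C_0,C_0]^{k+1}.
\]
\end{lemma}

\begin{proof}
Let $\chi(\xi)=\sum_i\dist(\xi_i,\lambda\Z)$. Since $p$ has no root, $|\tilde p|\ge|\lambda|^q$ whenever all counters lie in $\lambda\Z$. So $|\tilde p(\xi)|+O(\chi(\xi))\ge|\lambda|^q$ on the cube. For a small constant $\eps_1>0$, define
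\[
\psi_0(\xi)=\eps_1\lambda^{2q+1}\sum_i\xi_i-\chi(\xi),\qquad \psi_1=\lambda^{N_2}\psi_0,
\]
and let $\eps_2>0$ be much smaller than $\eps_1$.

Suppose first that $R(\xi,\xi')<\eps_2^{2k+2}\lambda^{N_2}$. Then $R_i<\eps_2^2\lambda^{2(N_1+2)}$ for some $i$. Let $\xi''$ be obtained from $\xi$ by adding $\lambda$ to $\xi_i$ if $i\ge1$, and by resetting the counters if $i=0$. Then $|\xi'-\xi''|\le\eps_2|\lambda|^{N_1+2}$. If $i\ge1$, then $\psi_0(\xi'')-\psi_0(\xi)=\eps_1\lambda^{N_1}$. If $i=0$, then $|\tilde p(\xi)|\le\eps_2|\lambda|^{N_1+2}$, so $\chi(\xi)$ is at least a constant times $|\lambda|^q$, and
\[
\psi_0(\xi'')-\psi_0(\xi)=\chi(\xi)-\eps_1\lambda^{2q+1}\sum_i\xi_i\ge\eps_1\lambda^{N_1}.
\]
Within distance $|\lambda|/2$ of $\xi''$, the function $\psi_0$ is bounded and has Lipschitz constant $O(1/|\lambda|)$. Hence
\[
\psi_1(\xi')-\psi_1(\xi)\ge\eps_1\lambda^N-O(\eps_2|\lambda|^{N+1})\ge\tfrac12\eps_1\lambda^N.
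\]

Otherwise $\lambda^{N_2}=O(R)$. As $R\ge(\lambda'-\lambda)^{2k+2}$, also $(\lambda')^{N_2}=O(R)$. So $\psi_1(\xi)$, $\psi_1(\xi')$, and $\lambda^N$ are all $O(R)$. In both cases $\psi=2\psi_1/\eps_1$ satisfies the inequality.
\end{proof}

Let $\cM$ be the set of monomials of degree at most $N$ in the coordinates of a state, and write $R(\xi,\xi')=\sum_{\mu,\mu'\in\cM}r_{\mu\mu'}\mu(\xi)\mu'(\xi')$. Our test has variables $z_\circ$, $z_1,\dots,z_5$, and $z_{i,\mu}$ for $i\in\Z_4$ and $\mu\in\cM$. Abbreviate $\alpha_i=z_{i,1}$. The \emph{penalty} $\cE$ is the sum of the following terms, over all $i\in\Z_4$ where applicable:
\begin{enumerate}[(a)]
\item $\|z_\circ^2-1\|^2$, and $\|z_\circ z_{i,\mu\mu'}-z_{i,\mu}z_{i,\mu'}\|^2$ whenever $\mu,\mu',\mu\mu'\in\cM$;
\item $\iint Q(y,y')\big(\sum_{\mu,\mu'}r_{\mu\mu'}z_{i,\mu}(y)z_{i+1,\mu'}(y')\big)^2$;
\item $\|Q(\alpha_{i+1}^2-\alpha_{i-1}^2)\|^2$;
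\item $\|z_2(z_\circ-\alpha_1)\|^2$, $\|z_4\alpha_1\|^2$, and $\|Q(z_1z_{0,\lambda^N})-z_2z_3-z_4z_5\|^2$.
\end{enumerate}
The \emph{signal} is $\cS=\|Q(z_2z_3)\|^2$. On expanding the squares, both $\cE$ and $\cS$ are tests. Informally, (a) describes four sets of points carrying states, (b) says that $Q$ joins consecutive sets only along moves, (c) says that the resulting flow is conserved, and (d) lets $\cS$ detect this flow.

\begin{proposition}\label{sound}
From $p$ and $C_0\ge1$ one can compute an integer $C_1$ with the following property. If $p$ has no integer root, then $\cS\le C_1\cE$ on every probability space, for every symmetric kernel $0\le Q\le C_0$ and all functions bounded by $C_0$ in absolute value.
\end{proposition}

\begin{proof}
Changing the sign of all variables at a point affects neither $\cE$ nor $\cS$, so assume $z_\circ\ge0$. Write $f\approx g$ if $\|f-g\|=O(\sqrt\cE)$. Let $D_i=\{\alpha_i\ge1/2\}$, and let $\xi^i(y)$ be the state whose coordinates are the values $z_{i,\mu}(y)$ for the monomials $\mu$ of degree one. By (a), $z_\circ\approx1$ and $\alpha_i\approx\alpha_i^2$, so $\alpha_i\approx\one_{D_i}$. Induction on the degree then gives $z_{i,\mu}\approx\one_{D_i}\mu(\xi^i)$. By (b) and the Cauchy--Schwarz inequality,
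\[
\iint_{D_i\times D_{i+1}}Q(y,y')\,R(\xi^i(y),\xi^{i+1}(y'))=O(\sqrt\cE).
\]
By (c), $Q(\one_{D_{i-1}}-\one_{D_{i+1}})\approx0$. Take the inner product with $\one_{D_i}\psi(\xi^i)$, sum over $i$, and use the symmetry of $Q$ to get
\[
\sum_i\iint_{D_i\times D_{i+1}}Q(y,y')\big(\psi(\xi^{i+1}(y'))-\psi(\xi^i(y))\big)=O(\sqrt\cE).
\]
As $N$ is even, Lemma~\ref{potential} now yields $\iint_{D_0\times D_1}Q(y,y')z_{0,\lambda}(y)^N=O(\sqrt\cE)$. By (d),
\[
z_2z_3\approx\one_{D_1}Q\big(z_1\one_{D_0}z_{0,\lambda}^N\big),
\]
so $\|z_2z_3\|_1=O(\sqrt\cE)$. Since $Q\le C_0$, we conclude that $\cS\le C_0^2\|z_2z_3\|_1^2=O(\cE)$.
\end{proof}

\paragraph{A colouring from a root.}
Suppose that $p$ has a root. We first build a finite model with $\cE=0<\cS$. The inner products between its functions will not depend on the root, so that they define a frame computable from $p$ alone.

Take a finite probability space with four \emph{classes} of mass $1/4$, indexed by $\Z_4$, in which each point carries a state. Each class has one \emph{idle} point for each state in the grid $\{0,\frac1{2N},\dots,1\}^{k+1}$. In addition, run four times through the cyclic sequence of moves given by the root. For the $t$-th state visited, put an \emph{active} point in class $t\bmod4$. All active points have the same tiny mass. By Lagrange interpolation, we can choose positive idle masses so that, within each class, the moments of the state up to degree $2N$ are those of the uniform distribution on the grid.

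Let $\Omega$ be the product of this space with uniform coordinates $g\in\{1,2,3\}$ and $s_0,\dots,s_5\in\{\pm1\}$. Let $I(y,y')=1$ if the classes of $y$ and $y'$ differ by $\pm1$, unless $y$ and $y'$ lie over cyclically consecutive active points and $s_3=s_3'$. In all other cases let $I(y,y')=0$. Define
\[
U_0(y,y')=-I(y,y')\,s_2s_2'\,(\one_{g=g'=1}-\one_{g=g'=2}),\qquad Q^\circ=1+U_0+U_0^4.
\]
Note that $U_01=0$ and that $U_0$ only joins classes of opposite parity. Let $D_i$ be the set of points of class $i$ with $g=s_2=1$, and let $D'=\{g=1\}\setminus D_1$. The function $\varphi=Q^\circ(s_3\lambda^N\one_{D_0})$ is odd in $s_3$, supported on $\{g=1\}$, and at most $1/8$ in absolute value. Put
\begin{align*}
z_\circ&=s_1,& z_{i,\mu}&=s_1\one_{D_i}\mu(\xi),& z_1&=s_1s_3\one_{g=1},\\
z_2&=s_1s_4\one_{D_1},& z_3&=s_1s_4(\varphi\one_{D_1}+c'\one_{D'}),\\
z_4&=s_1s_5\one_{D'},& z_5&=s_1s_5(\varphi\one_{D'}+c''\one_{D_1}),
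\end{align*}
where $c',c''\in(0,5)$ are chosen so that $\|z_3\|=\|z_5\|=1$.

With $Q=Q^\circ$, the terms (a) and (d) vanish by definition. On $D_i\times D_{i+1}$ we have $Q^\circ=1-I$, which is supported on moves, so (b) vanishes. Every active point has one successor and one predecessor, of equal mass. Hence $U_0(\one_{D_{i+1}}-\one_{D_{i-1}})=0$, and (c) vanishes. On $D_1$, the function $\varphi$ is zero over idle points and a positive multiple of $s_3$ over active points. Therefore $Q^\circ(z_2z_3)$ is nonzero at the active points of $D_0$. So $\cE=0$, and $\cS$ has a value $\cS^\circ>0$.

The functions $s_1\one_{g=1}$, $z_{i,\mu}$, $z_1,\dots,z_5$ are supported on $\{g=1\}$, odd in $s_1$, and independent of $s_0$. By the choice of the idle masses and by parity in $s_3,s_4,s_5$, their Gram matrix is rational and depends only on $k$ and $N$. Gram--Schmidt orthogonalisation, without normalising and discarding zero vectors, gives fixed rational combinations $v_1,\dots,v_r$ of them.

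The \emph{mirror} is the involution of $\Omega$ that exchanges $g=1$ with $g=2$ and changes the signs of $s_0$ and $s_2$. Let $\bar v_i$ be the mirror image of $v_i$. With $n=2r+2$, define
\[
e_0=s_0,\qquad e_{2i-1}=v_i+\bar v_i,\qquad e_{2i}=v_i-\bar v_i,\qquad e_{n-1}=s_1\one_{g=3},\qquad e_n=s_1s_2\one_{g=3}.
\]
These functions are orthogonal, have mean zero, and are alternately odd and even under the mirror. Their rational span $\cV$ contains all the variables of the test. For a small rational $\eps_0>0$, let
\[
X_1=\eps_0(e_{n-1}\otimes e_n+e_n\otimes e_{n-1}),\qquad X_2=\eps_0\sum_{j<n}(e_j\otimes e_{j+1}+e_{j+1}\otimes e_j).
\]
This is a frame. Indeed, $X_1^2$ is a multiple of the projection $\Pi$ onto the span of $e_{n-1}$ and $e_n$, and $X_2\Pi-X_1=\eps_0\,e_{n-2}\otimes e_{n-1}$. Multiplying by the transpose, and then by $X_1$ on both sides, we obtain $e_n\otimes e_n$ as a polynomial without constant term. The vectors $X_2^je_n$ span $\cV$, so we obtain every operator. In the basis $e_0,\dots,e_n$, the frame and the variables are described by rational data that can be computed whether or not $p$ has a root.

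\begin{proposition}\label{witness}
One can compute $\eps_0$ from $p$ so that the following holds for the test $\cT=C_1\cE-\cS$ with any $C_1$. If $p$ has a root, then for every small $\eta>0$ there is a graphon with $\nu=\eta$ such that $\tau_+(F)=\tau_-(F)$ for all flowers $F$ and all graphs $F=F(T,j)$, and
\[
\iota_\kappa=O(\eta^3),\qquad \cT_\kappa=-(\cS^\circ+o(1))\eta^4\qquad\text{as }\eta\to0.
\]
Here the implied constants may depend on the root.
\end{proposition}

\begin{proof}
We begin with a device that changes $5$-cycle counts without changing degrees. For functions $f_1,\dots,f_5$ on $\Omega$, indexed by $\Z_5$, let
\[
\Theta[f_1,\dots,f_5](y_1,\dots,y_5)=\sum_\phi\prod_if_{\phi(i)}(y_i),
\]
where $\phi$ runs through the ten symmetries of the $5$-cycle. Suppose that the $f_i$ are nonnegative, and rescale them to have equal maxima without changing $\Theta$. Add new uniform coordinates $l\in\Z_5$ and $\chi\in\{\pm1\}^{\Z_5}$, and define
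\[
V\big((y,l,\chi),(y',l',\chi')\big)=5^{4/5}\,\one_{l'=l\pm1}\sum_{j\in\Z_5}\chi_j\chi_j'\sqrt{f_{l+j}(y)f_{l'+j}(y')}.
\]
Average the product of $V$ around a $5$-cycle over the new coordinates. The signs $\chi$ force all five edges to use the same $j$, and the values of $l$ must go once round $\Z_5$. So the average is $\Theta[f_1,\dots,f_5]$, and $-V$ gives its negative. Also $|V|\le19\prod_i\|f_i\|_\infty^{1/5}$, and $V$ averages to zero over $\chi$ at either end.

A signed sum $\Theta$ of such expressions, with arbitrary real functions, is handled by splitting the functions into positive and negative parts and using separate new coordinates for each product. Let $V$ now denote the sum of the resulting kernels, and let $U=U'+V$ for a kernel $U'$ on $\Omega$. Then the product of $1+\kappa U$ around a $5$-cycle averages to $\prod_i(1+\kappa U'(y_i,y_{i+1}))+\kappa\Theta$. Sign changes of $\chi$, and simultaneous shifts of $l$ and the indices of $\chi$, preserve $U$ and act transitively on the new coordinates. Hence $d$ and $h$ are functions on $\Omega$, and $T_1,T_2$ map functions on $\Omega$ to functions on $\Omega$. From now on we restrict these operators to such functions.

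Let $\beta=3\cdot\one_{g=3}$, and let $f,f'$ have mean zero. Taking marginals shows that, in the colour $\kappa=+1$,
\begin{itemize}
\item $\Theta[f,f',\beta,\beta,\beta]$ adds $f\otimes f'+f'\otimes f$ to $T_1$ and nothing to $T_2$ or $h$;
\item $\Theta[f,\beta,f',\beta,\beta]$ adds $f\otimes f'+f'\otimes f$ to $T_2$ and nothing to $T_1$ or $h$;
\item $\Theta[f/2,\beta,\beta,\beta,\beta]$ adds $f\otimes\beta+\beta\otimes f$ to both $T_1$ and $T_2$, and $f$ to $h$.
\end{itemize}
For a number $\vartheta=O(\eta)$ chosen below, we use these to add $\vartheta s_0$ to $h$ and $X_i+\vartheta J$ to $T_i$, where
\[
J=s_0\otimes\beta+\beta\otimes s_0-(\beta-1)\otimes s_0\beta-s_0\beta\otimes(\beta-1).
\]
On functions of $s_0$ alone, $J$ acts as the kernel $s_0+s_0'$. We take
\[
U'=U_0+U_1,\qquad U_1(y,y')=\tfrac32\,\eta\,(s_0+s_0')\one_{g\ne g'}.
\]
In every $\Theta$ used, at least one of any two consecutive functions is supported on $\{g=3\}$. So $V$, like $U_1$, vanishes on the support of $U_0$. The $e_j$ are bounded independently of the root, so we can compute $\eps_0$ for which $X_1$ and $X_2$ contribute at most $1/2$ to $|V|$. Then $|U|\le1$ for small $\eta$, and $W=(1+U)/2$ is a graphon.

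We have $u=\eta s_0$ and $Uu=\eta^2=x$, so $\eps=0$, $\zeta=0$, and $u^2=x$. The kernels $U'$, $X_i$, and $J$ change sign under the mirror. The mirror therefore exchanges $d,h,T_1,T_2$ for the two colours. This gives $D=0$ and $\tau_+(F)=\tau_-(F)$, and it suffices to consider $\kappa=+1$.

Write $T_i=T_i'+X_i+\vartheta J$, where $T_i'$ is computed from $1+U'$. Both $T_i'$ and $J$ annihilate functions that are odd in $s_1$. Now apply $T_i'$ to a function of $s_0$, expanding each edge of the $5$-cycle as $1+U_0+U_1$. The term with five edges $U_0$ vanishes, since $U_0$ is bipartite. In any other term containing $U_0$, a maximal path of edges $U_0$ has an end other than the root, and averaging over $s_2$ at that end gives zero. What remains is symmetric in the three values of $g$. So $T_i'$ maps functions of $s_0$ to functions of $s_0$, on which it acts as $1+2\eta(s_0+s_0')+O(\eta^2)$.

By~\eqref{S} and the mirror symmetry, it follows that $h=S_0(x)+(2\eta+O(\eta^2)+\vartheta)s_0$. Choose $\vartheta=-(c+2)\eta+O(\eta^2)$ so that $\rho=0$. Then $\delta=0$, $\nu=\eta$, and $h=1-c\eta s_0+O(\eta^2)$.

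On functions of $s_0$, the operator $T_i'+\vartheta J$ now acts as $h\otimes h+O(\eta^2)$, so it sends $e_0/h$ to $O(\eta^2)$. It annihilates $e_j/h$ for $j\ge1$. Moreover, $\E(e_je_l/h)=(1+O(\eta^2))\E(e_je_l)$ for all $j$ and $l$, by parity in $s_0$ and $s_1$. Therefore
\[
Q_i(z/h)=(X_iz)/h+O(\eta^2)\qquad\text{for each }z\in\cV.
\]
The function $a$ depends only on $s_0$ and has $\pi$-mean zero, so it is a multiple of $e_0/h$. By Lemma~\ref{labels}, the multiplier is $(1+o(1))\eta$. Since $P(X)e_0=0$ for all $P\in\cR$, we get $\iota=O(\eta^3)$. We also get $P_z(Q)a/\|a\|\to z$ as $\eta\to0$.

Finally, as $\eta\to0$, the measure $\pi$ tends to the original measure, and $Q_1$ tends to the kernel
\[
(1+U_0(y,y'))(1+U_0^4(y,y'))+X_1(y,y')=Q^\circ(y,y')+X_1(y,y').
\]
The test applies its operator only to functions that are even in $s_1$, and $X_1$ annihilates these. Hence $\cT_\kappa/\|a\|^4\to-\cS^\circ$.
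\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Given $p$, compute the frame above, with $\eps_0$ from Proposition~\ref{witness}. We next choose $C_0$. Fix a colour, let $\nu$ be small, and put $\Omega'=\{h\ge1/2\}$. Since $h=1+O(|u|+|S-S_0(x)|+|\rho|+x)$ and $\E u^6=O(\nu^6)$, the complement of $\Omega'$ has $\pi$-measure $O(\nu^6)$. The operator $Q_i'=\one_{\Omega'}Q_i\one_{\Omega'}$ has a nonnegative symmetric kernel with respect to $\pi$, and this kernel is at most $256$. As the polynomials $P_z$ have no constant term, we can compute $C_0\ge256$ such that $|P_z(Q')a|\le C_0\|a\|$ pointwise for every variable $z$ of the test.

Take $C_1$ from Proposition~\ref{sound}, let $\cT=C_1\cE-\cS$, and take $G$ from Proposition~\ref{gadgets}.

Suppose that $p$ has no root. Replacing $Q_i$ by $Q_i'$ in a quantity $t_A$ amounts to inserting the indicator that all the $Y_v$ lie in $\Omega'$. So this replacement changes $\cT_\kappa$ by $O(\nu^6)$, and afterwards $\cT_\kappa$ is nonnegative by Proposition~\ref{sound}. As $\iota^2+O(\iota\nu^3)\ge-O(\nu^6)$, we obtain
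\[
L(G)\ge-C_2\nu^6
\]
for small $\nu$, where $C_2$ is computed from $p$. Since $L(G)$ is bounded, we can increase $C_2$ so that this holds for every graphon. None of these computations requires knowing whether $p$ has a root.

Choose an integer $K\ge(C_2+1)/c_0$ for which $G+K\cdot B$ has nonnegative coefficients, and let $K'$ be a positive common denominator of these. Let $H_p$ be the disjoint union of graphs described by $K'(G+K\cdot B)$. Each of its blocks is an edge or a $5$-cycle.

If $p$ has no root, then $L(H_p)\ge\nu^6\ge D$ for every graphon, by Proposition~\ref{base}. So $H_p$ is common by~\eqref{gibbs}. If $p$ has a root, then the graphons of Proposition~\ref{witness} satisfy
\[
\log\tau_+(H_p)=\log\tau_-(H_p)=L(H_p)=-K'(\cS^\circ+o(1))\eta^4+O(\eta^6).
\]
This is negative for small $\eta$, so $H_p$ is uncommon.
\end{proof}

It remains to construct the degenerate minimum.

\begin{proof}[Proof of Proposition~\ref{base}]
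In this proof, implied constants do not depend on $c$ unless we say so.

\emph{Choice of $m$ and $m'$.} In the notation of Lemma~\ref{flower}, $\Phi_{1,0}(x)=S_0(x)$, $\Phi_{2,c}(x)=S_0(x)^2/A_{-c}(\sqrt x)$, and $\Phi_{0,2c}(x)=A_{2c}(\sqrt x)$. Putting $x=\theta^2/c^2$, we are led to
\[
\Psi_c(\theta)=(m+2)\log S_0(\theta^2/c^2)-\log A_{-c}(\theta/c)+m'\log A_{2c}(\theta/c).
\]
As $c\to\infty$, the functions $c^2\log S_0(\theta^2/c^2)$, $\log A_{-c}(\theta/c)$, and $\log A_{2c}(\theta/c)$ converge to $5\theta^2$, $\log\cosh\theta$, and $\log\cosh2\theta$. The convergence is uniform on a complex neighbourhood of any bounded real interval.

Requiring the coefficients of $\theta^2$ and $\theta^4$ in $\Psi_c$ to vanish is a rational linear system in $(m+2)/c^2$ and $m'$. It is nonsingular for large $c$, which is the independence claimed, and its solution tends to $(3/40,1/16)$. We take this solution. All three graphs in $B$ have $\gamma_3=0$. So Lemma~\ref{flower}, equation~\eqref{average}, and the boundedness of $L$ give $L(B)=O(\nu^6)$, with a constant depending on $c$.

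The limit of $\Psi_c$ is $\Psi(\theta)=\frac38\theta^2-\log\cosh\theta+\frac1{16}\log\cosh2\theta$. With $t=\tanh^2\theta$, we have $\Psi''(\theta)=t^2(2+t)/(1+t)^2$. Hence $\Psi(\theta)/\theta^6$ is positive on the real line, with value $1/15$ at zero. For each $\theta_0$, there is therefore $c_1>0$ such that, for all large $c$,
\begin{equation}\label{onevar}
\Psi_c(\theta)\ge c_1\theta^6\qquad(0\le\theta\le\theta_0).
\end{equation}

\emph{A first bound.} Let $M=\frac12\sum_\kappa h_\kappa\log(h_\kappa d_\kappa^c)$. We have $L(C_5)=\log\E S+D$ and $\tau(F_{2,c})=\E h\cdot\E_\pi(hd^c)$. By Jensen's inequality,
\begin{equation}\label{split}
L(B)\ge(m+1)(\log\E S+D)+\frac{\E M}{\E S}+m'L(K_{1,2c}).
\end{equation}
Pointwise, $M\ge-O(1+c|u|)$. This is clear where $|u|\le1/2$, and elsewhere it follows from $d^2\ge h/8$. Similarly $L(K_{1,2c})\ge-O(c\sqrt x)$: use $\E d^{2c}\ge(1-|\eps|)^{2c}$ if $|\eps|\le1/2$, and $\E d^{2c}\ge(\E h/8)^c$ otherwise. Since $\log\E S\ge\log(1+5x)\ge x$, we get
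\[
L(B)\ge c^2x/20-O(1+c\sqrt x).
\]
Fix $\theta_0$ so that the right side is at least $1$ when $c^2x\ge\theta_0^2$. As $\nu$ is bounded, we may assume from now on that $c^2x<\theta_0^2$.

\emph{Truncation.} Let $v_0$ be a large constant, and put
\[
v=cu,\qquad w=v\one_{|v|\le v_0},\qquad \theta^2=\E w^2,\qquad \tau=\E v^2-\theta^2,\qquad V=\Var(w^2),
\]
\[
\Gamma=c^2(\eps^2+\|\zeta\|^2+D)+\tau+V.
\]
Below, $C$ denotes constants depending only on $\theta_0$. The symbols $O$ and $o$ refer to $c\to\infty$ with $\theta_0$ and $v_0$ fixed, uniformly in $W$. We estimate the three terms of~\eqref{split} in turn. By~\eqref{S},
\begin{equation}\label{first}
\log\E S=\log S_0(\theta^2/c^2)+(5+o(1))\big(\tau/c^2+\eps^2+\|\zeta\|^2\big).
\end{equation}
Also $\|u^2-x\|^2\le2V/c^4+2\tau/c^2$, so $\Var S=O(\Gamma/c^2)$.

For the second term, let $f(t)=\log A_{-c}(\sqrt t/c)$ on $[0,v_0^2]$. Where $|v|\le v_0$, we have the identity
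\[
M=S\log S-Sf(w^2)+S\sum_\kappa p_\kappa\log\frac{p_\kappa}{q_\kappa},\qquad p_\kappa=\frac{h_\kappa}{2S},\quad q_\kappa=\frac{1+\Delta(\kappa u)}2.
\]
By Pinsker's inequality, the last term is at least $\rho^2/(2S)\ge\rho^2/64$. Where $|v|>v_0$, we have $M\ge-C|v|$ and $f(w^2)=0$. Hence, everywhere,
\[
M\ge S\log S-Sf(w^2)+\rho^2/64-C|v|\one_{|v|>v_0}.
\]
The function $f$ converges with all its derivatives to $\log\cosh\sqrt t$, whose second derivative is negative by the product formula for $\cosh$. So $\E f(w^2)\le f(\theta^2)-c_2V$ for some $c_2=c_2(v_0)>0$. Moreover, $\Cov(S,f(w^2))=O(\sqrt{V\Gamma}/c)=o(\Gamma)$. As $\E(S\log S)\ge\E S\log\E S$ and $1\le\E S\le2$, we obtain
\begin{equation}\label{second}
\frac{\E M}{\E S}\ge\log S_0(\theta^2/c^2)-\log A_{-c}(\theta/c)+c_2V+\frac{\|\rho\|^2}{128}-\frac{C\tau}{v_0}-o(\Gamma).
\end{equation}

For the third term, let $s_\kappa=\E(1+\kappa w/c)^{2c}$, so that $s_\kappa\ge e^{-3\theta_0}$ for large $c$. Since $\E d_\kappa^{2c}\ge s_\kappa-\tau/v_0^2$ and $\tau\le\theta_0^2$, we have $\log\E d_\kappa^{2c}\ge\log s_\kappa-C\tau/v_0$ when $v_0$ is large. We also have
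\[
(\E w)^2\le2c^2\eps^2+2(\tau/v_0)^2\le2c^2\eps^2+C\tau/v_0.
\]
Write $s_\kappa=A_{2c}(\theta/c)(1+Y_c+\kappa Y_c')$, and define $Y_\infty,Y'_\infty$ in the same way from $\E e^{2\kappa w}$ and $\cosh2\theta$. Split $(1+\kappa w/c)^{2c}$ into its even and odd parts in $w$, and expand around $w^2=\theta^2$. This gives
\[
Y_c=O(V),\quad Y_c-Y_\infty=o(V),\qquad Y_c'=O(|\E w|+\sqrt V),\quad Y_c'-Y_\infty'=o(|\E w|+\sqrt V).
\]
As $\omega_+-\omega_-=O(\sqrt\Gamma/c)$, it follows that
\begin{align*}
\sum_\kappa\omega_\kappa\log s_\kappa&=\log A_{2c}(\theta/c)+\tfrac12\log\big((1+Y_c)^2-(Y_c')^2\big)+o(\Gamma)\\
&=\log A_{2c}(\theta/c)+\tfrac12\log\big(\E e^{2w}\,\E e^{-2w}\big)-\log\cosh2\theta+o(\Gamma).
\end{align*}
Let $\sigma^2=\Var w$, and let $Z$ be the difference of two independent copies of $w$. Then $\E Z^2=2\sigma^2$ and $\E Z^4\ge8\sigma^4$. By log-convexity of moments, $\E Z^{2j}\ge\frac12(2\sigma)^{2j}$ for all $j\ge1$. Therefore
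\[
\E e^{2w}\,\E e^{-2w}=\E\cosh2Z\ge1+\tfrac12(\cosh4\sigma-1)=\cosh^22\sigma.
\]
The derivative of $\log\cosh2\sqrt t$ is at most $2$, so $\log\cosh2\sigma\ge\log\cosh2\theta-2(\E w)^2$. Hence
\begin{equation}\label{third}
L(K_{1,2c})\ge\log A_{2c}(\theta/c)-4c^2\eps^2-\frac{C\tau}{v_0}-o(\Gamma).
\end{equation}

Substitute \eqref{first}, \eqref{second}, and~\eqref{third} into~\eqref{split}. As $m/c^2\to3/40$ and $m'\to1/16$,
\[
L(B)\ge\Psi_c(\theta)+\Big(\frac38-\frac C{v_0}\Big)\tau+\frac{c^2\eps^2}8+\frac{3c^2\|\zeta\|^2}8+\frac{3c^2D}{40}+c_2V+\frac{\|\rho\|^2}{128}-o(\Gamma).
\]
Fix $v_0$ with $C/v_0\le1/8$, and then take $c$ large. By~\eqref{onevar}, $L(B)$ is at least a positive constant times $\theta^6+\Gamma+\|\rho\|^2$. Since $c^2x=\theta^2+\tau$ and $\|u^2-x\|^2=O(\Gamma)$, this is at least a positive constant times $\nu^6$.
\end{proof}

\section{Concluding remarks}

Theorem~\ref{main} leaves room for classifications within restricted families of graphs. Our proof relies on disjoint unions to add up and cancel contributions exactly, so it does not cover connected graphs, let alone the highly connected ones considered in~\cite{KL23}.

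\begin{question}\label{connected}
Is it decidable whether a connected graph is common? What about $k$-connected graphs, for a fixed $k$?
\end{question}

We expect a negative answer. However, joining the components of $H_p$ creates new terms of order $\nu^2$ and $\nu^4$, all of which would have to be controlled exactly. A $2$-connected example would also contain even cycles, and the absence of these is what leaves the kernel $U_0$ free in our construction.

Odd cycles are essential to the argument, so it says nothing about bipartite graphs. A counterexample to Sidorenko's conjecture has recently been announced~\cite{O26}, but it remains open whether any bipartite graph is uncommon; see~\cite{C26}.

\end{document}
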